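\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{Non-uniruledness of $\ell$-adic towers in positive characteristic}
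\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the covers of high level attached to a geometrically semisimple
$\ell$-adic local system of maximal variation on a variety over a finite field
are not uniruled, even inseparably. In dimension at most three we show that they
are also of general type.
\end{abstract}

\maketitle

Throughout the paper $q$ is a power of a prime $p$, the field $k$ is an algebraic
closure of~$\F_q$, and $\ell\neq p$ is a prime. Varieties are integral. The maps in
the definitions of uniruled and unirational varieties are \emph{not} required to be
separable.

\section{Introduction}

This paper deals with the birational geometry of covers defined by level structures.
Fix a normal geometrically irreducible variety $U$ of dimension $d\ge 1$ over $\F_q$,
not necessarily proper, and a continuous representation
$$\rho\colon\pi_1(U)\longrightarrow\GL_r(\Z_\ell).$$
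Let $\Gamma=\rho(\pi_1(U_k))$ be the geometric monodromy group, and let $U_n\to U_k$ be
the connected \'etale cover whose group is the image of $\Gamma$ in $\GL_r(\Z/\ell^n\Z)$.

\begin{question}\label{question:main}
Suppose that $\Gamma$ acts semisimply, and that $\rho$ does not come from a variety of
smaller dimension. Is $U_n$ non-uniruled for $n\gg 0$? Is it of general type?
\end{question}

For curves the answer is positive: A.\,Cadoret and A.\,Tamagawa~\cite{CT} showed that
the genus is unbounded in such towers. Over $\mathbb{C}$ there are results in all
dimensions, due among others to K.\,Zuo~\cite{Zuo}, Y.\,Brunebarbe~\cite{Bru}, and
B.\,Cadorel, Y.\,Deng and K.\,Yamanoi~\cite{CDY}. They rely on Hodge theory or on
harmonic maps. In positive characteristic these tools are missing. Moreover, a variety
of general type may be unirational, so pluricanonical forms say nothing about the first
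half of the question. As far as we know, both halves have been open for general $\rho$
when $d\ge 2$.

We make the assumption on $\rho$ precise as follows.

\begin{definition}\label{definition:nondegenerate}
A \emph{fibration} is a dominant rational map $\phi\colon U_k\dashrightarrow S$ such that
$k(S)$ is algebraically closed in $k(U)$. We write $\Gamma_\phi\subset\Gamma$ for the
monodromy group of its geometric generic fiber. We call $\rho$ \emph{non-degenerate} if
there is no fibration with $\dim S<d$ for which $\Gamma_\phi$ is virtually unipotent,
that is, has a unipotent subgroup of finite index.
\end{definition}

\begin{remark}\label{remark:semisimple}
The subgroup $\Gamma_\phi$ is normal in $\Gamma$. If $\Gamma$ acts semisimply, then
$\Gamma_\phi$ is therefore virtually unipotent only when it is finite. In this case
non-degeneracy means \emph{maximal variation}: $\Gamma_\phi$ is infinite whenever
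$\dim S<d$. Semisimplicity holds for all pure local systems, for instance for the
cohomology of a smooth projective family \cite[3.4.1]{Deligne}.
\end{remark}

Our main result has no assumptions on $p$, $d$ or $\rho$, and does not use resolution
of singularities.

\begin{theorem}\label{theorem:main}
There is a fibration $\phi\colon U_k\dashrightarrow S$ with the following properties.
\begin{itemize}
\item[(i)] The group $\Gamma_\phi$ is virtually unipotent.
\item[(ii)] For $n\gg0$ the map $U_n\dashrightarrow S$ contracts every covering family of
rational curves. In other words, if $R$ is a function field over $k$ and
$k(U_n)\subset R(t)$ is a finite extension, then $k(S)\subset R$.
\end{itemize}
\end{theorem}

This settles the first half of Question~\ref{question:main}.

\begin{corollary}\label{corollary:main}
If $\rho$ is non-degenerate, then $U_n$ is not uniruled for $n\gg0$. If $\Gamma$ is not
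virtually unipotent, then $U_n$ is not unirational for $n\gg0$.
\end{corollary}

\begin{remark}\label{remark:Fermat}
Unipotent groups have to be excluded, even when the covers are of general type. Let $U$
be the complement of four general lines in $\PP^2$, and let $\rho$ be the sum of the
Kummer representations attached to a basis of its units modulo constants. Then $U_n$ is
birational to the Fermat surface of degree $\ell^n$, which is of general type for
$\ell^n\ge5$. If $\ell$ is odd and $p$ has even order modulo $\ell$, then all these
surfaces are unirational~\cite{SK}.
\end{remark}

The same method produces differential forms. The next theorem may be compared with the
construction of symmetric differentials over $\mathbb{C}$ in~\cite{BKT}.

\begin{theorem}\label{theorem:forms}
Let $\rho$ be non-degenerate. Assume that for some $n_1\ge1$ a dense open subset of
$U_{n_1}$ is the complement of a simple normal crossing divisor in a smooth projective
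variety. Then for $n\gg0$ the variety $U_n$ is birational to a smooth projective variety
$X$ such that the subsheaf of $\bigoplus_j\Omega^j_X$ generated by global sections has
big determinant.
\end{theorem}

The assumption on $U_{n_1}$ holds if $U$ is smooth and projective. It always holds when
$d\le3$, by~\cite{CP}. In these dimensions we also settle the second half of
Question~\ref{question:main}; for $d\ge 4$ we leave that half open.

\begin{theorem}\label{theorem:dim3}
If $\rho$ is non-degenerate and $d\le3$, then $U_n$ is birational to a smooth projective
variety of general type for $n\gg0$. In particular, if $U$ is moreover smooth and
projective, then $U$ itself is of general type.
\end{theorem}

In characteristic zero a finite group of birational selfmaps can be split along the
maximal rationally connected fibration, and the fiberwise part is controlled by the
Jordan property~\cite{PS}. We use a splitting of this kind, along a fibration defined by
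zero-cycles. To control the fiberwise part we count points. Its elements do not change
the number of points on a twisted form of the cover modulo a power of $q$, by the
argument of H.\,Esnault~\cite{Esnault}. On the other hand, very few twisted forms have
any points.

\smallskip
In~\S\ref{section:basic} we collect the congruences that we need.
In~\S\ref{section:alterations} we replace the covers $U_n$ by a tower of alterations.
In~\S\ref{section:groups} we prove Proposition~\ref{proposition:key}, on which all three
theorems rest. They are deduced in~\S\S\ref{section:proof-main}--\ref{section:proof-dim3},
and some remaining problems are listed in~\S\ref{section:discussion}.

\section{Basic congruences}
\label{section:basic}

The material of this section is essentially known; see \cite{BS}, \cite{Esnault}
and~\cite{Kahn}.

Let $Y$ be a smooth projective variety over $\F_q$, possibly not geometrically connected.
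By~\cite{Deligne} the eigenvalues of the Frobenius $\Fr$ on $H^i(Y)=H^i(Y_k,\bar\Q_\ell)$
are algebraic integers of absolute value $q^{i/2}$.

\begin{definition}
We denote by $B^i(Y)\subset H^i(Y)$ the sum of the generalized eigenspaces for those
eigenvalues $\lambda$ for which $\lambda/q$ is not an algebraic integer. We put
$B(Y)=\bigoplus_i B^i(Y)$.
\end{definition}

Congruences below are understood in the ring of algebraic integers.

\begin{lemma}\label{lemma:count}
Let a finite group $G$ act on $Y$ over $\F_q$, let $H\subset G$ be a normal subgroup,
and let $g\in G/H$. The number of points $x\in(Y/H)(k)$ with $\Fr^m(x)=g(x)$ is
congruent modulo $q^m$ to
$$\sum_i(-1)^i\Tr\big((g^{-1}\Fr^m)^*\mid B^i(Y)^H\big).$$
\end{lemma}
\begin{proof}
Above each such $x$ there are exactly $|H|$ pairs $(y,\sigma)$, where $y\in Y(k)$, the
element $\sigma\in G$ lifts $g$, and $\Fr^m(y)=\sigma(y)$. By the Lefschetz formula our
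number is thus the alternating trace on $H^*(Y)^H$. The eigenvalues of
$(g^{-1}\Fr^m)^*$ on $H^*(Y)^H/B(Y)^H$ are divisible by $q^m$.
\end{proof}

\begin{lemma}\label{lemma:nonzero}
Let a finite group $H$ act on $Y$. Then for some $m\ge1$ the number
$P_m=|(Y/H)(\F_{q^m})|$ is not divisible by $q^m$.
\end{lemma}
\begin{proof}
Write $P_m=\sum c_\lambda\lambda^m$, where $\lambda$ runs over the distinct eigenvalues
of $\Fr$ on $H^*(Y)^H$. The eigenvalue $1$ occurs only in degree zero, so $c_1=1$. Put
$$Q(t)=\prod_{\lambda\ne1}(t-\lambda)=\sum_j Q_jt^j.$$
Then $\sum_jQ_jP_{m+j}=Q(1)\neq0$ for every $m\ge 1$. A non-zero algebraic integer is not
divisible by all powers of $q$.
\end{proof}

Fix an algebraically closed field $\KK$ of infinite transcendence degree over $k$. A
point of $Y(\KK)$ is \emph{generic} if it lies over the generic point of $Y$. Let $Y$ and
$Y'$ be smooth projective varieties of dimension $d$ over $\F_q$. A correspondence
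$\alpha\in\CH^d(Y\times Y')_\Q$ induces maps
$$\alpha_*\colon\CH_0(Y_\KK)_\Q\to\CH_0(Y'_\KK)_\Q,\qquad
\alpha^*\colon H^i(Y')\to H^i(Y).$$
The latter commutes with $\Fr$, so it maps $B(Y')$ to $B(Y)$.

\begin{lemma}\label{lemma:generic}
If $\alpha_*[y]=0$ for a generic point $y\in Y(\KK)$, then $\alpha^*B(Y')=0$.
\end{lemma}
\begin{proof}
Extension of the ground field is injective on Chow groups with rational coefficients.
Hence $\alpha$ vanishes over the generic point of $Y$, and is supported on $D\times Y'$
for a divisor $D\subset Y$. Let $\tilde D$ be the disjoint union of smooth projective
alterations of the components of $D$. Then $\alpha$ is the direct image of a cycle with
rational coefficients on $\tilde D\times Y'$. Therefore $\alpha^*$ factors through
$H^{i-2}(\tilde D)(-1)$, where all eigenvalues of $\Fr$ are divisible by $q$.
\end{proof}

\begin{corollary}\label{corollary:descent}
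Let $Y\dashrightarrow Y'$ be a dominant map such that the finite extension
$\F_q(Y)/\F_q(Y')$ is normal, possibly inseparable. Suppose that its automorphism group
$H$ acts biregularly on $Y$. Then the graph of the map induces an isomorphism
$B(Y')\simeq B(Y)^H$.
\end{corollary}
\begin{proof}
Let $\alpha$ be the graph, $\beta$ its transpose, and $e$ the degree of the map. For
generic points $y$ and $y'$ one has
$$\alpha_*\beta_*[y']=e[y'],\qquad\beta_*\alpha_*[y]=\frac{e}{|H|}\sum_{h\in H}[h(y)].$$
By Lemma~\ref{lemma:generic} the map $e^{-1}\beta^*\alpha^*$ is the identity of $B(Y')$,
and $e^{-1}\alpha^*\beta^*$ is the projection of $B(Y)$ onto $B(Y)^H$.
\end{proof}

\section{Towers of alterations}
\label{section:alterations}

Embed $K=\F_q(U)$ into $\KK$, and let $\bar K\subset\KK$ be its algebraic closure. We
regard $\rho$ as a representation of $\Aut(\bar K/K)$, and also of $\Aut(\KK/K)$. Let
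$\Pi$ be its image, and let $\Pi(n)\subset\Pi$ be the kernel of reduction modulo
$\ell^n$. For $n\ge1$ this is a pro-$\ell$ group. Let $K_n\subset\bar K$ be the Galois
extension of $K$ with group $\Pi/\Pi(n)$, so that $k(U_n)=kK_n$.

\begin{remark}\label{remark:fibration}
Let $E$ be an algebraically closed field with $k\subset E\subset\bar K$ which is
preserved by $\Aut(\KK/kK)$. The minimal polynomial over $kK$ of any element of $E$ has
coefficients in $E$, so $E$ is the algebraic closure of $E\cap kK$. Thus $E$ defines a
fibration $\phi\colon U_k\dashrightarrow S$ with
$$k(S)=E\cap kK,\qquad\Gamma_\phi=\rho\big(\Aut(\KK/KE)\big).$$
\end{remark}

We use the equivariant form of de Jong's theorem.

\begin{theorem}[{\cite[Theorem~5.13]{dJ}}]\label{theorem:dJ}
Let $L/K$ be a finite normal extension, let $X$ be a projective model of $L$ on which
$\Aut(L/K)$ acts biregularly, and let $Z\subsetneq X$ be a closed subset. Then there are
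a finite normal extension $L'/K$ containing $L$ and a smooth projective model $Y$ of $L'$
such that $\Aut(L'/K)$ acts biregularly on $Y$, the map $Y\to X$ is a morphism, and the
preimage of $Z$ lies in a simple normal crossing divisor.
\end{theorem}

Apply this theorem to the normalization in $K_1$ of a projective model of $K$, and then
repeatedly to the normalization of the variety just obtained in the compositum of its
function field with the next field $K_n$. We get smooth projective varieties
$$Y_1\longleftarrow Y_2\longleftarrow\cdots$$
over $\F_q$. The function field $L_n\subset\bar K$ of $Y_n$ contains $K_n$ and is normal
over $K$, and $G_n=\Aut(L_n/K)$ acts biregularly on $Y_n$. We choose $Y_1$ so that the
pull-back of $\rho$ is unramified outside a simple normal crossing divisor. Put
$$H_n=\Aut(L_n/K_n),\qquad B_n=B(Y_n)^{H_n}.$$
The group $G_n/H_n=\Pi/\Pi(n)$ acts on $B_n$. For $n\ge n_0$,
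Corollary~\ref{corollary:descent} gives an isomorphism
\begin{equation}\label{eq:invariants}
B_n^{\Pi(n_0)}\simeq B_{n_0}
\end{equation}
that respects the grading and $\Fr$. For $g\in\Pi$ put
$$N_{n,m}(g)=\big|\{x\in(Y_n/H_n)(k)\mid\Fr^m(x)=g(x)\}\big|.$$

The point of the next lemma is that the set $\Lambda$ does not depend on $n$.

\begin{lemma}\label{lemma:Frobenius}
For every $m\ge 1$ there is a finite set $\Lambda\subset\bar\Q_\ell$ with the following
property. If $N_{n,m}(g)\neq0$, then the coset $g\Pi(n)$ contains an element all of whose
eigenvalues lie in $\Lambda$.
\end{lemma}
\begin{proof}
Let $Z_n$ and $Z$ be the normalizations of $Y_1$ in $L_n$ and in $\bar K$. By assumption
there are a lift $\sigma_n\in G_n$ of $g\Pi(n)$ and a point of $Y_n(k)$ on which
$\sigma_n$ agrees with $\Fr^m$. The image $z\in Z_n(k)$ of this point has the same
property. Choose $x\in Z(k)$ above $z$. The group $\Aut(\bar K/L_n)$ is transitive on
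each fiber of $Z(k)\to Z_n(k)$. Hence $\sigma_n$ has a lift $\sigma\in\Aut(\bar K/K)$
with $\sigma(x)=\Fr^m(x)$.

Put $c=|G_1|$ and $M=cm$. The element $\tau=\sigma^c$ satisfies
\begin{equation}\label{eq:tau}
\tau\in\Aut(\bar K/L_1),\qquad\tau(x)=\Fr^M(x).
\end{equation}
It is enough to show that the matrices $\rho(\tau)$, for all pairs $(\tau,x)$
satisfying~\eqref{eq:tau}, have finitely many characteristic polynomials. The point $x$
lies over the finite set $Y_1(\F_{q^M})$, and the points of one fiber are conjugate. So
we may fix $x$. Then $\tau$ runs over a single coset of the inertia group $I$ of $x$ in
the decomposition group $D\subset\Aut(\bar K/L_1)$.

The group $\rho(I)$ is pro-$\ell$, and the ramification divisor has simple normal
crossings. By Abhyankar's lemma $\rho(I)$ is abelian, and is topologically generated by
the local monodromies around the branches of this divisor. Conjugation by $\rho(\tau)$
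raises its elements to the power $q^{\pm M}$, so their eigenvalues are roots of unity.
Hence the unipotent elements of $\rho(I)$ form a subgroup $I^u$ of finite index, which is
normal in $\rho(D)$. A normal unipotent subgroup acts trivially on the
semisimplification of a representation. Therefore the characteristic polynomial is
constant on each coset of $I^u$ in $\rho(D)$, and the assertion follows.
\end{proof}

\section{Groups acting trivially on cohomology}
\label{section:groups}

\begin{lemma}\label{lemma:coset}
Let $\mathbf P\subset\GL_r$ be a connected algebraic group over $\bar\Q_\ell$, let
$\mathbf D\subset\mathbf P$ be a connected closed normal subgroup, and let
$g\in\mathbf P$. If the eigenvalues of all elements of $g\mathbf D$ lie in a finite set,
then $\mathbf D$ is unipotent.
\end{lemma}
\begin{proof}
Choose a Borel subgroup of $\mathbf P$ containing $g$. It contains a conjugate of every
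torus of $\mathbf P$. Since $\mathbf D$ is normal, it thus contains a maximal torus
$\mathbf T$ of $\mathbf D$. Put the Borel subgroup in triangular form, with diagonal
characters $\chi_1,\ldots,\chi_r$. For $t\in\mathbf T$ the eigenvalues of $gt$ are
$\chi_i(g)\chi_i(t)$. So all $\chi_i$ are trivial on $\mathbf T$, and $\mathbf T$ is
trivial.
\end{proof}

We can now prove our main auxiliary statement.

\begin{proposition}\label{proposition:key}
Let $\Delta\subset\Pi$ be the group of elements that act trivially on $B_n$ for all $n$.
Then $\Delta$ is virtually unipotent.
\end{proposition}
\begin{proof}
Let $\mathbf P$ and $\mathbf D$ be the identity components of the Zariski closures of
$\Pi$ and $\Delta$. Since $\Delta$ is normal in $\Pi$, the group $\mathbf D$ is normal in
$\mathbf P$. Choose $n_0\ge1$ with $\Pi(n_0)\subset\mathbf P$. By
Lemma~\ref{lemma:nonzero} there is an $m$ such that
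$$P=\big|(Y_{n_0}/H_{n_0})(\F_{q^m})\big|$$
is not divisible by $q^m$. Let $\Lambda$ be given by Lemma~\ref{lemma:Frobenius}, and let
$\Sigma\subset\Pi$ be the closed set of elements whose eigenvalues all lie in $\Lambda$.

Let $n\ge n_0$. Lemma~\ref{lemma:count} and~\eqref{eq:invariants} give
$$\sum_{g\in\Pi(n_0)/\Pi(n)}N_{n,m}(g)\equiv[\Pi(n_0):\Pi(n)]\cdot P\pmod{q^m}.$$
The index on the right is a power of $\ell$. Hence there is $g_n\in\Pi(n_0)$ such that
$N_{n,m}(g_n)$ is not divisible by $q^m$. Using Lemma~\ref{lemma:count} again, we get
$$N_{n,m}(g_n\delta)\equiv N_{n,m}(g_n)\pmod{q^m}$$
for all $\delta\in\Delta$. In particular, $N_{n,m}(g_n\delta)\ne0$. Thus
$g_n\Delta\subset\Sigma\cdot\Pi(n)$ by Lemma~\ref{lemma:Frobenius}.

Let $g$ be a limit point of the sequence $g_n$ in the compact group $\Pi(n_0)$. Then
$g\Delta\subset\Sigma$. The condition that defines $\Sigma$ is Zariski closed, so it
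holds on $g\mathbf D$. By Lemma~\ref{lemma:coset} the group $\mathbf D$ is unipotent.
\end{proof}

\begin{remark}\label{remark:large-n}
By~\eqref{eq:invariants}, an element belongs to $\Delta$ as soon as it acts trivially on
$B_n$ for all $n\gg0$.
\end{remark}

\section{Proof of Theorem~\ref{theorem:main}}
\label{section:proof-main}

We need a substitute for the maximal rationally connected fibration
(cf.~\cite[\S\S IV.4--5]{Kollar}) that does not depend on a model. It is provided by the
following known fact (cf.~\cite[\S2]{Rovinsky}), for which we include a proof.

\begin{lemma}\label{lemma:field}
Let $y$ be a finite tuple of elements of $\KK$, and let $\mathcal S\subset\Aut(\KK/k)$ be
a subgroup containing $\Aut(\KK/k(y))$. Call an algebraically closed subfield
$E\subset\KK$ of finite transcendence degree over $k$ \emph{admissible} if
$\Aut(\KK/E)\subset\mathcal S$. Then there is a smallest admissible field.
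\end{lemma}
\begin{proof}
The algebraic closure of $k(y)$ is admissible. For an admissible field $E$ let $Z_E$ be
the locus of $y$ over $E$, that is, the smallest subvariety of the affine space that is
defined over $E$ and contains $y$. Choose $E$ so that $Z=Z_E$ has maximal dimension.

Let $E'$ be any admissible field. Call $\tau\in\Aut(\KK/E')$ \emph{general} if $\tau(y)$
is a generic point of $Z_{E'}$ over $EE'$. For such $\tau$ let $W$ be the locus of
$\tau(y)$ over $E$. Then $W$ contains $Z_{E'}$, hence $y$, and hence $Z$. On the other
hand, $\tau^{-1}(W)$ is the locus of $y$ over the admissible field $\tau^{-1}(E)$. So
$W=Z$ by maximality. This shows that $Z$ contains the locus of $y$ over every admissible
field. In particular, it contains $\tau^{-1}(Z)$, so that $\tau(Z)=Z$.

Given $\sigma\in\Aut(\KK/E')$, choose $\tau\in\Aut(\KK/E')$ such that $\tau(y)$ is
generic in $Z_{E'}$ over $EE'\sigma^{-1}(E)$. Then both $\tau$ and $\sigma\tau$ are
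general, whence $\sigma(Z)=Z$. Thus $Z$ is defined over $E'$. Consequently the algebraic
closure $E_0$ of the field of definition of $Z$ over $k$ lies in every admissible field.

It remains to check that $E_0$ is admissible. Let $\sigma\in\Aut(\KK/E_0)$, and let $z$
be a generic point of $Z$ over $E\sigma(E)$. The points $z$ and $\sigma^{-1}(z)$ are
generic in $Z$ over $E$. So they equal $\tau_1(y)$ and $\tau_2(y)$ for some
$\tau_1,\tau_2\in\Aut(\KK/E)$. Then $\tau_1^{-1}\sigma\tau_2$ fixes $y$, and therefore
$\sigma\in\mathcal S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
The inclusion $L_n\subset\KK$ defines a generic point $y_n\in Y_n(\KK)$. Put
$$c_n=\frac1{|H_n|}\sum_{h\in H_n}[h(y_n)]\in\CH_0(Y_{n,\KK})_\Q,$$
and let $\mathcal S_n\subset\Aut(\KK/k)$ be the stabilizer of $c_n$. It contains
$\Aut(\KK/kL_n)$. Let $E_n\subset\bar K$ be the smallest admissible field for
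$\mathcal S_n$, given by Lemma~\ref{lemma:field}. The direct image of $c_{n+1}$ is $c_n$,
so $\mathcal S_{n+1}\subset\mathcal S_n$ and $E_n\subset E_{n+1}$. These fields are
algebraically closed and have transcendence degree at most $d$. Hence for $n\gg0$ they
are all equal to one field~$E$.

Let $\tau\in\Aut(\KK/kK)$, and let $g\in G_n$ be its restriction to $L_n$. Then
$\tau(y_n)=g(y_n)$. Since $H_n$ is normal in $G_n$, we get
\begin{equation}\label{eq:cycle}
\tau(c_n)=g_*c_n.
\end{equation}
The map $g_*$ commutes with $\Aut(\KK/k)$, so $\tau(c_n)$ and $c_n$ have the same
stabilizer. Thus $\tau$ normalizes $\mathcal S_n$ and preserves $E_n$. By
Remark~\ref{remark:fibration} the field $E$ defines a fibration
$\phi\colon U_k\dashrightarrow S$.

Suppose in addition that $\tau$ is trivial on $E$. Then $g_*c_n=c_n$ by~\eqref{eq:cycle}.
Applying Lemma~\ref{lemma:generic} to the correspondence
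$(g-1)\circ\sum_{h\in H_n}h$, we see that $g$ acts trivially on $B_n$. Therefore
$\Gamma_\phi\subset\Delta$, and assertion~(i) follows from
Proposition~\ref{proposition:key}.

Now let $E_n=E$, and let $kK_n\subset R(t)$ be a finite extension. Embed $R(t)$ into
$\KK$ over $kK_n$, and denote by $E'$ the algebraic closure of $R$. Let $C$ be the smooth
projective curve over $E'$ with function field $E'(t)L_n$. It comes with morphisms to
$\PP^1_{E'}$ and to $Y_{n,E'}$. The fiber of $C$ over the point $t\in\PP^1(\KK)$ is
mapped to the conjugates of $y_n$ over $E'(t)$. Since $E'(t)$ contains $K_n$, each of
them has the form $h(y_n)$ with $h\in H_n$. After averaging over $H_n$ we obtain a
correspondence from $\PP^1$ to $Y_n$, defined over $E'$, which sends $[t]$ to a positive
multiple of $c_n$. The class $[t]\in\CH_0(\PP^1_\KK)$ is fixed by $\Aut(\KK/E')$, and
hence so is $c_n$. Thus $E'$ is admissible for $\mathcal S_n$, and
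$$k(S)\subset E\cap R(t)\subset E'\cap R(t)=R.$$
This proves assertion~(ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:main}]
Take $\phi$ as in Theorem~\ref{theorem:main}, and let $n\gg0$. If $\rho$ is
non-degenerate, then $\dim S=d$, so $k(S)$ is not contained in any field $R$ of
transcendence degree $d-1$. Hence $U_n$ is not uniruled.

If $k(U_n)\subset k(t_1,\ldots,t_d)$ is a finite extension, apply
Theorem~\ref{theorem:main}(ii) with $t=t_i$ for each $i$. This gives $k(S)=k$, so
$\Gamma=\Gamma_\phi$ is virtually unipotent.
\end{proof}

\section{Proof of Theorem~\ref{theorem:forms}}
\label{section:proof-forms}

First we show that differential forms detect the action of a tame group on the space
$B(X)$.

\begin{lemma}\label{lemma:forms}
Let $X$ be a smooth projective variety of dimension $d$ over $\F_q$, and let $A$ be a
group of order prime to $p$ acting on $X$. If $A$ acts trivially on $H^0(X,\Omega^j_X)$
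for all $j\ge0$, then it acts trivially on $B(X)$.
\end{lemma}
\begin{proof}
Consider the idempotent $e=1-|A|^{-1}\sum_{a\in A}a$. By Serre duality
$eH^d(X,\Omega_X^j)=0$ for all $j$. In the de Rham--Witt complex, the kernel of the
surjection $W_{m+1}\Omega^j_X\to W_m\Omega^j_X$ equals
$V^m\Omega^j_X+\mathrm{d}V^m\Omega^{j-1}_X$; see \cite[I.3.2]{Illusie}. The functor $H^d$
is right exact on abelian sheaves on $X$, so induction gives $eH^d(X,W_m\Omega^j_X)=0$
for all $m$. Passing to the limit, we get $eH^d(X,W\Omega^j_X)=0$. By
\cite[II.3.5]{Illusie} the space $H^d(X,W\Omega_X^j)_\Q$ is the part of
$H^{d+j}_{\mathrm{crys}}(X)_\Q$ with slopes in $[j,j+1)$. So
$eH^{d+j}_{\mathrm{crys}}(X)_\Q$ has no slopes in this interval.

Suppose that $\Fr$ has an eigenvalue $\lambda$ on $eB^i(X)$. Apply the hard Lefschetz
theorem to an $A$-invariant ample class defined over $\F_q$. It shows that $i\le d$, and
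that $q^{d-i}\lambda$ is an eigenvalue on $eH^{2d-i}(X)$. By \cite[Theorem~2]{KM} the
characteristic polynomial of $\Fr$ on this space has rational coefficients and coincides
with its crystalline counterpart. Since $\lambda$ is integral and $\lambda/q$ is not,
this polynomial has a root of slope in $[d-i,d-i+1)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:forms}]
The statement is not affected by a finite extension of $\F_q$. So we may assume that
$K_{n_1}$ has a geometrically irreducible smooth projective model on which $\rho$ is
unramified outside a simple normal crossing divisor. For $n\ge n_1$ the normalization of
this model in $K_n$ is a tame cover, and hence is toroidal. Functorial resolution of
toroidal singularities \cite[\S3.4]{IT} gives a smooth projective model $X_n$ of $K_n$ on
which the $\ell$-group $\Pi(n_1)/\Pi(n)$ acts biregularly. This group is transitive on
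the components of $X_{n,k}$, one of which is birational to $U_n$. By
Corollary~\ref{corollary:descent} there is an equivariant isomorphism $B(X_n)\simeq B_n$.

Let $V_n\subset\bigoplus_j\Omega^j_{kK_n/k}$ be the space of forms that are regular on a
smooth projective model of $kK_n$. It does not depend on the model, so it is preserved by
the semilinear action of $\Aut(\KK/K)$. Since $K_{n+1}/K_n$ is separable, we have
$V_n\subset V_{n+1}$. Put $V=\bigcup V_n$. The span of $V$ over the field $\bigcup kK_n$
has dimension $s\le2^d$. Choose its basis $\omega_1,\ldots,\omega_s$ in $V_{n_2}$, for
some $n_2\ge n_1$.

Let $M$ be the field generated over $k$ by the coordinates of all elements of $V$ in this
basis. Equivalently, $M$ is generated by the ratios of non-zero determinants of
$s$-tuples of elements of $V$. The second description shows that $\Aut(\KK/K)$ preserves
$M$ and its algebraic closure $E$. Let $\phi$ be the fibration defined by $E$. The group
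$$\Theta=\rho\big(\Aut(\KK/K_{n_2}E)\big)$$
is normal in $\Pi$, lies in $\Pi(n_1)$, and has finite index in $\Gamma_\phi$. It fixes
the forms $\omega_i$ and all the coordinates, so it acts trivially on $V$. Being normal,
it acts trivially on the regular forms on every component of $X_{n,k}$. Hence
$\Theta\subset\Delta$ by Lemma~\ref{lemma:forms} and Remark~\ref{remark:large-n}.

By Proposition~\ref{proposition:key} the group $\Gamma_\phi$ is virtually unipotent.
Since $\rho$ is non-degenerate, $M$ has transcendence degree $d$. For $n\gg0$ the
coordinates of the elements of $V_n$ therefore already generate a field of transcendence
degree $d$. Let $X$ be a smooth projective model of $kK_n$, and let
$\EE\subset\bigoplus_j\Omega^j_X$ be the subsheaf generated by $V_n$. By Cramer's rule
these coordinates are ratios of sections of $\det\EE$. Thus $\det\EE$ is big.
\end{proof}

\section{Proof of Theorem~\ref{theorem:dim3}}
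\label{section:proof-dim3}

Recall that the canonical class of a non-uniruled smooth projective variety is
pseudo-effective. In positive characteristic this follows from~\cite{MM} and the duality
between pseudo-effective divisors and movable curves \cite[Theorem~2.22]{FL}.

Over $\mathbb C$ the next lemma holds in every dimension, by a theorem of F.\,Campana and
M.\,P\u{a}un~\cite{CaPa}. We prove it by Miyaoka's method of taking the quotient by a
destabilizing foliation (cf.~\cite{Langer}).

\begin{lemma}\label{lemma:big}
Let $X$ be a non-uniruled smooth projective variety of dimension $d\le3$ over $k$.
Suppose that the subsheaf $\EE\subset\bigoplus_j\Omega^j_X$ generated by global sections
has big determinant. Then $K_X$ is big.
\end{lemma}
\begin{proof}
Otherwise $K_X$ lies on the boundary of the pseudo-effective cone. So there is a non-zero
real class of curves $\gamma$ that is non-negative on this cone and satisfies
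$K_X\cdot\gamma=0$. We compute degrees and slopes of sheaves with respect to $\gamma$.
Since $\det\EE$ is big, $\deg\EE>0$. Hence some $\Omega^j_X$ has a subsheaf of positive
degree. Here $j\neq0,d$, so $j$ equals $1$ or $d-1$. As
$\Omega_X^{d-1}\simeq T_X(K_X)$, in both cases $T_X$ is not semistable.

Let $\FF\subset T_X$ be the maximal destabilizing subsheaf; its existence for real
classes is shown in \cite[\S2]{GKP} by an argument that does not use the characteristic.
Let $\mu>0$ be its slope, and put $\mathscr Q=T_X/\FF$. We claim that $\FF$ is closed
under brackets and $p$-th powers. Below $F$ is the absolute Frobenius, and we ignore
subsets of codimension two.

If $\FF$ has rank one, then it is closed under brackets. The map $F^*\FF\to\mathscr Q$
given by $p$-th powers vanishes, because the slopes of subsheaves of $\mathscr Q$ are
less than $\mu$.

Let $\FF$ have rank two, so that $d=3$ and $\deg\mathscr Q=-2\mu$. The map
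$\det\FF\to\mathscr Q$ given by brackets vanishes for degree reasons. Suppose that the
map $F^*\FF\to\mathscr Q$ is non-zero, and let $\mathscr A$ be its kernel. Then
$$\deg\mathscr A\ge(2p+2)\mu,\qquad\deg(F^*\FF/\mathscr A)\le-2\mu.$$
Since $\FF$ is semistable, $\mathscr A$ does not descend to a subsheaf of $\FF$. By
Cartier descent, the canonical connection induces a non-zero map
$$\mathscr A\longrightarrow(F^*\FF/\mathscr A)\otimes\Omega^1_X.$$
So $\Omega^1_X$ has a subsheaf of rank one and degree at least $(2p+4)\mu$. This is
impossible, because $\Omega_X^1$ is an extension of semistable sheaves of slopes $-\mu$
and $2\mu$. The claim is proved.

Let $\pi\colon X\to Z=X/\FF$ be the quotient. It is finite and purely inseparable, so the
normal variety $Z$ is $\Q$-factorial and non-uniruled. By~\cite{CP} it has a projective
resolution. The canonical class of the resolution is pseudo-effective, and hence so is
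$K_Z$. On the other hand, by \cite[Corollary~3.4]{Ekedahl} one has
$$\pi^*K_Z=K_X-(p-1)c_1(\FF),$$
and this class is negative on $\gamma$. The contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:dim3}]
By~\cite{CP} the assumption of Theorem~\ref{theorem:forms} holds. For $n\gg0$ the variety
$X$ provided by that theorem is non-uniruled by Corollary~\ref{corollary:main}. So it is
of general type by Lemma~\ref{lemma:big}. If $U$ is smooth and projective, then
$K_{U_n}$ is the pull-back of $K_U$, and thus $K_U$ is big as well.
\end{proof}

\section{Discussion}
\label{section:discussion}

We conclude with three questions that our arguments do not answer.

\begin{question}
Does Theorem~\ref{theorem:dim3} hold for $d\ge4$?
\end{question}

Under the assumption of Theorem~\ref{theorem:forms}, the only missing step is
Lemma~\ref{lemma:big}. Its proof uses resolution of singularities of $X/\FF$ and the
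small rank of $T_X$. In higher dimensions exterior powers of a semistable tangent sheaf
need not be semistable a priori, at least for small $p$.

\begin{question}
Does Corollary~\ref{corollary:main} hold for $\ell=p$, or for semisimple representations
of $\pi_1(U_k)$ with perfect Lie algebra that do not descend to a finite field?
\end{question}

Lemma~\ref{lemma:Frobenius} needs both tame inertia and a finite ground field that is the
same for all levels.

\begin{question}
Let $\Gamma$ act semisimply. Is there a level $n$ such that $\rho$ has finite geometric
monodromy on the normalization of every rational curve in $U_n$, whether or not the curve
moves?
\end{question}

Theorem~\ref{theorem:main} can be applied to the normalization of any given subvariety of
$U$, but the level that it yields depends on the subvariety.

\end{document}
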